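\documentclass[onecolumn,nofootinbib,10pt]{revtex4}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cP}{{\cal P}}

\begin{document}

\title{On the regularized relative entropy of entanglement for Gaussian states}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive an exact single-copy formula for the regularized relative entropy of entanglement of every Gaussian state, pure or mixed, with any number of modes and parties. The formula is both a supremum and an infimum over holomorphic families of pure Gaussian states through a purification. It implies that this measure is additive and computable on Gaussian states, and it gives the optimal rate of entanglement testing. We also show that the separable state closest in relative entropy to an entangled Gaussian state is never Gaussian.
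\end{abstract}

\maketitle

\section{Introduction}

The entanglement of a Gaussian state is encoded in its covariance matrix. The criteria of Simon \cite{simon}, Duan et al.\ \cite{duan} and Werner and Wolf \cite{ww} use this matrix to decide separability. Garcia-Chung \cite{source} wrote the covariance matrix of the pure state generated by a symplectic matrix ${\bf M}$ as $\frac12{\bf M}{\bf M}^T$, and thereby turned separability into a condition on the blocks of ${\bf M}$. Such conditions do not say how much entanglement is present.

For measures related to the preparation of a state, this quantitative problem was recently solved. Adesso \cite{adesso} and Gao and Adesso \cite{ga1,ga2} proved that Gaussian decompositions attain the entanglement of formation, the entanglement cost and their R\'enyi versions of order above one. They also proved that the separable state closest in fidelity to a bipartite Gaussian state can be taken Gaussian.

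Less is known about the relative entropy of entanglement $E_R$ \cite{vp} and its regularization $E_R^\infty$. The latter bounds the distillable secret key \cite{hhho} and, in finite dimension, is the optimal rate at which a state can be distinguished from all separable states \cite{stein}. Its definition involves arbitrary separable states of arbitrarily many copies. It equals the entanglement entropy for bipartite pure states \cite{vp}, and it is known to equal a hashing rate for the outputs of certain single-mode channels (see Table I of \cite{twoway}). For general Gaussian states, the usual substitute is the upper bound $E_R^G$ obtained by allowing only Gaussian separable states \cite{scheel,chen}. Mishra and Wilde \cite{mw} proved that $E_R^G$ is additive, gave an algorithm for it, and found a full-rank state with $E_R<E_R^G$. To our knowledge, no formula for $E_R^\infty$ of a general Gaussian state has been given.

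Can the exact value of $E_R^\infty$ nevertheless be obtained from the covariance matrices of a single copy? We will show that it can, provided that the Gaussian reference state is replaced by a holomorphic family of pure Gaussian states. The result is Eq.~(\ref{Main}). The method borrows from Calder\'on's complex interpolation \cite{calderon} and from the dual maps that Lempert attached to extremal discs \cite{lempert}.

Section \ref{Prelim} collects the tools on pure Gaussian states. In Section \ref{Formula} we prove a lower and an upper bound on $E_R^\infty$ and then show that they meet. In Section \ref{Discussion} we draw the consequences and prove that $E_R<E_R^G$ for every entangled Gaussian state.

\section{Preliminaries}\label{Prelim}

We use natural logarithms, $\hbar=1$, and vacuum covariance $\frac12{\bf 1}$. The symplectic form is $\Omega$, a bar denotes complex conjugation, and the norm of a matrix is its operator norm.

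Let $\rho$ be a Gaussian state of finitely many modes shared by $k\ge2$ parties. Its first moments can be removed by local displacements. A state is separable if it lies in the trace-norm closed convex hull of the $k$-fold product states, and entangled otherwise. With $D(\rho\|\sigma)=\Tr\rho(\log\rho-\log\sigma)$, one defines
\begin{equation}
E_R(\rho)=\inf_{\sigma\ {\rm separable}}D(\rho\|\sigma),\qquad
E_R^\infty(\rho)=\lim_{m\to\infty}\frac1m E_R(\rho^{\otimes m}),
\end{equation}
where each party holds its modes from all the copies. The limit exists by subadditivity.

Fix a Gaussian purification of $\rho$, with $n$ modes in total and covariance $\frac12{\bf M}{\bf M}^T$, where ${\bf M}\in Sp(2n,\mathbb R)$. We regard the purifying modes as party $k+1$, which may be empty if $\rho$ is pure. For objects on these $n$ modes, the words product, local and block refer to all $k+1$ parties.

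Centered pure Gaussian states are parametrized by the Siegel disc $\cD=\{Z\in\mathbb C^{n\times n}:Z=Z^T,\ \|Z\|<1\}$ \cite{folland}. The vectors $|Z\rangle=\exp(\frac12\sum Z_{xy}a_x^\dagger a_y^\dagger)|0\rangle$ depend holomorphically on $Z$ and satisfy
\begin{equation}
a_x|Z\rangle=\sum_yZ_{xy}a_y^\dagger|Z\rangle,\qquad \langle W|Z\rangle=\det(1-\bar WZ)^{-1/2}. \label{Null}
\end{equation}
We put
\begin{equation}
K(Z)=-\tfrac12\log\det(1-\bar ZZ),\qquad \psi_Z=e^{-K(Z)/2}|Z\rangle ,
\end{equation}
and write $V_Z$ for the covariance matrix of the unit vector $\psi_Z$. The function $K$ is convex, because it is $-\frac12\log\det$ of the positive matrix $\left(\begin{smallmatrix}1&Z\\ \bar Z&1\end{smallmatrix}\right)$.

A symplectic matrix $\left(\begin{smallmatrix}{\bf A}&{\bf B}\\ {\bf C}&{\bf D}\end{smallmatrix}\right)$ acts on $\cD$ by $Z\mapsto(\alpha Z+\beta)(\bar\beta Z+\bar\alpha)^{-1}$, where $2\alpha={\bf A}+{\bf D}+i({\bf C}-{\bf B})$ and $2\beta={\bf A}-{\bf D}+i({\bf B}+{\bf C})$. This map is holomorphic near the closure of $\cD$. In terms of the blocks of ${\bf M}$, our purification is therefore $\psi_{Z_0}$ with
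\begin{equation}
Z_0=[{\bf A}-{\bf D}+i({\bf B}+{\bf C})]\,[{\bf A}+{\bf D}+i({\bf B}-{\bf C})]^{-1}. \label{Z0}
\end{equation}
The product states correspond to the set $\cP\subset\cD$ of block-diagonal matrices. Local symplectic matrices act transitively on $\cP$.

By Takagi's factorization, a symplectic matrix brings any pair $(Z,W)$ to $(\diag(\tanh r_j),0)$ with $r_j\ge0$. The numbers $e^{\pm2r_j}$ are the eigenvalues of $V_W^{-1}V_Z$. We need two invariants of the pair,
\begin{align}
d(Z,W)&=\sum_j\log\cosh r_j=\tfrac12\log\det(V_Z+V_W)=-\log|\langle\psi_W|\psi_Z\rangle|^2\nonumber\\
&=K(Z)+K(W)+\log|\det(1-\bar WZ)|, \label{dDef}\\
s(Z,W)&=\sum_jr_j ,
\end{align}
and their minima over product states,
\begin{equation}
G(Z)=\min_{W\in\cP}d(Z,W),\qquad R(Z)=\min_{W\in\cP}s(Z,W). \label{GR}
\end{equation}
Thus $R$ is the least total squeezing left after a local symplectic transformation. Since $d\le s\le d+n\log2$, comparison with $W=0$ gives
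\begin{equation}
0\le G\le R\le K+n\log2 . \label{Dom}
\end{equation}
The same comparison confines both minimizations to the compact set where $K(W)\le n\log[2/(1-\|Z\|)]$. Hence the minima exist, and $G$ and $R$ are continuous.

We now prove three properties of these functions. The first belongs to the family of Gaussian optimality statements that began with Lieb \cite{lieb}. For three parties it is closely related to the order-$\infty$ result of \cite{ga2}. It is only a tool here, and we give a direct proof.

\medskip\noindent
(a) {\it The largest squared overlap of $\psi_Z$ with a unit product vector, Gaussian or not, is $e^{-G(Z)}$. The minimizer $W(Z)$ that defines $G(Z)$ is unique, and it is $0$ if the diagonal blocks of $Z$ vanish. Moreover $G(Z\oplus Z')=G(Z)+G(Z')$.}

Move a minimizer to $W=0$ by a local transformation. As $d(Z,W)=K(Z)-\re\tr\bar WZ+O(\|W\|^2)$, the diagonal blocks of $Z$ then vanish. Direct sums preserve this property. It therefore suffices to show that, for any $Z$ with vanishing diagonal blocks, the vacuum is the only unit product vector maximizing $|\langle\phi|Z\rangle|$, up to a phase.

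A maximizer $\phi=\bigotimes_i\phi_i$ exists, since weak convergence of bounded factors implies weak convergence of their tensor product. Choose its phase so that $\langle\phi|Z\rangle=\lambda>0$. By maximality, the contraction of $|Z\rangle$ with all factors except $\phi_i$ is $\lambda\phi_i$. In particular $\phi_i$ is a Schwartz vector. Pairing (\ref{Null}) with $\phi$ shows that the means $z_x=\langle\phi|a_x|\phi\rangle$ satisfy $z=Z\bar z$, so $z=0$.

On the space ${\cal K}=\bigoplus_i\phi_i^\perp$ define the symmetric form, antilinear in both arguments,
\[
b(\xi,\eta)=\lambda^{-1}\sum_{i\ne j}\Big\langle\xi_i\otimes\eta_j\otimes\bigotimes_{l\ne i,j}\phi_l\Big|Z\Big\rangle .
\]
For complex $t$, the vector $\bigotimes_i(\phi_i+t\xi_i)$ has overlap $\lambda[1+\frac12\bar t^{\,2}b(\xi,\xi)+O(|t|^3)]$ with $|Z\rangle$ and norm $1+\frac12|t|^2\|\xi\|^2+O(|t|^4)$. Hence $|b(\xi,\xi)|\le\|\xi\|^2$, and polarization gives $|b(\xi,\eta)|\le\|\xi\|\|\eta\|$.

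For a mode $x$ of party $i$ let $u_x=a_x\phi_i$, which lies in $\phi_i^\perp$ because $z=0$. Define the block-diagonal map $Y:\mathbb C^n\to{\cal K}$ by $Yc=\sum_xc_xu_x$. Pair (\ref{Null}) with $\eta\otimes\bigotimes_{l\ne i}\phi_l$, where $\eta\in\phi_i^\perp$. Only modes $y$ outside party $i$ contribute, so $\langle\eta,u_x\rangle=\sum_yZ_{xy}b(u_y,\eta)$. For $c$ supported on party $i$, the choice $\eta=Yc$ gives
\[
\|Yc\|^2=b(Y\overline{Zc},Yc)\le\|Y\|\,\|Z\|\,\|c\|\,\|Yc\| .
\]
Since $Y$ is block diagonal, $\|Y\|\le\|Z\|\|Y\|$. Thus $Y=0$, and $\phi$ is the vacuum.

\medskip\noindent
(b) {\it The vector $\psi_Z$ is an integral of unit product vectors against a positive measure of mass $e^{s(Z,W)/2}$, for any $W\in\cP$.}

We use the expansion of squeezed states in coherent states along a line \cite{janszky}. Take $W=0$ and $Z=U\diag(\tanh r_j)U^T$ with $U$ unitary. Let $y_j$ be independent centered real normal variables with variances $\tanh r_j$. Then $|Z\rangle$ is the expectation of $\exp[\sum_x(Uy)_xa_x^\dagger]|0\rangle$, which is a product vector of norm $e^{|y|^2/2}$. The resulting mass is $e^{-K(Z)/2}\prod_j(1-\tanh r_j)^{-1/2}=\prod_je^{r_j/2}$.

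\medskip
For the third property we introduce
\begin{equation}
h_W(Z)=K(Z)-d(Z,W)=-\log|\det(1-\bar WZ)|-K(W),\qquad P(Z,W)=(1-\bar WZ)^{-1}\bar W .
\end{equation}
The function $h_W$ is pluriharmonic near the closure of $\cD$. The matrix $P(Z,W)$ is symmetric, and its norm is at most $(1-\|Z\|)^{-1}$. The derivative of $h_W$ at $Z$ in the direction $Y$ is $\re\tr[P(Z,W)Y]$, and that of $K$ is $\re\tr[P(Z,Z)Y]$. Since $\bar WZ$ is a strict contraction,
\begin{equation}
1+P(Z,W)Z=(1-\bar WZ)^{-1}\quad\hbox{has Hermitian part at least }\tfrac12 . \label{Half}
\end{equation}

\noindent
(c) {\it For $Z,W\in\cD$ and $0<\epsilon<1$ there is $X\in\cD$ such that}
\begin{equation}
P(Z,X)=\epsilon P(Z,Z)+(1-\epsilon)P(Z,W),\qquad d(Z,X)+s(X,W)\le d(Z,W)+n\epsilon . \label{Gap}
\end{equation}

The first relation says that, at the point $Z$, the differential of $d(\cdot,X)$ is $1-\epsilon$ times that of $d(\cdot,W)$. Both relations are thus symplectically invariant, and we may take $W=0$ and $Z=\diag(\lambda_j)$ with $\lambda_j\ge0$. The first is solved by $X=\diag(x_j)$ with $x_j=\epsilon\lambda_j/(1-\lambda_j^2+\epsilon\lambda_j^2)\in[0,\lambda_j]$. For this choice,
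\[
d(Z,X)+s(X,0)-d(Z,0)=\sum_j\log\frac{1-x_j\lambda_j}{1-x_j}=\sum_j\log\frac{1+\lambda_j}{1+\lambda_j-\epsilon\lambda_j}\le n\epsilon .
\]

\medskip
Finally, we recall three facts about the Hardy spaces $H^p$ of the unit disc \cite{duren}. From now on, an integral with no measure shown is taken against normalized arc length on the unit circle. (i) If $u\ge0$ lies in $L^p$ and $\log u$ is integrable, the outer function $f$ with boundary modulus $u$ and $f(0)=\exp\int\log u$ lies in $H^p$. (ii) A function in $H^p$, $p>0$, whose boundary values lie in $L^{p'}$ belongs to $H^{p'}$. (iii) A function $f\in H^1$ is the Poisson integral of its boundary values. If $f\not\equiv0$, then $\log|f|$ is integrable and $\log|f(0)|\le\int\log|f|$.

\section{Regularized relative entropy of entanglement}\label{Formula}

By a {\it disc} we mean a holomorphic map $\zeta\mapsto Z(\zeta)$ from $|\zeta|<1$ to $\cD$ whose boundary values lie in $\cD$ almost everywhere and satisfy $\int K(Z)<\infty$. Its center is $Z(0)$. Its cost is
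\begin{equation}
J[Z]=\int d(Z,Z(0))=\int K(Z)-K(Z(0)), \label{Cost}
\end{equation}
where the second equality is the mean value property of $h_{Z(0)}\circ Z$. For $0<\theta<1$ let $\Gamma=\{e^{it}:|t|<\pi\theta\}$, an arc of measure $\theta$, and define
\begin{equation}
I^-_\theta[Z]=\frac1\theta\left(\int_\Gamma G(Z)-J[Z]\right),\qquad
I^+_\theta[Z]=\frac1\theta\left(\int_\Gamma R(Z)+J[Z]\right). \label{IDef}
\end{equation}

Polynomial discs suffice to approximate these quantities. Indeed, the Fej\'er means $Z_l$ of a disc are polynomials with the same center. They map the closed unit disc into $\cD$ and converge to $Z$ almost everywhere on the circle. By convexity, $K(Z_l)$ is at most the corresponding Fej\'er mean of $K(Z)$, and these means converge in $L^1$. By (\ref{Dom}), all the integrands are then uniformly integrable, so $I_\theta^\pm[Z_l]\to I_\theta^\pm[Z]$.

Let $S=S(\rho)$ be the von Neumann entropy of $\rho$, which is finite. We first prove that every disc centered at $Z_0$ satisfies
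\begin{equation}
I_\theta^-[Z]\le E_R^\infty(\rho)+S\le I_\theta^+[Z]. \label{Sandwich}
\end{equation}
For this we may assume that $Z$ is a polynomial mapping the closed unit disc into $\cD$.

\medskip\noindent{\it Splitting many copies.}
Fix $\eta>0$. Define a bounded function $h$ on the circle by $h=-\theta\eta$ outside $\Gamma$ and, on $\Gamma$, by one of the two rules
\begin{equation}
h=\tfrac12\big(G(Z)-I_\theta^-[Z]\big)+(1-\theta)\eta,\qquad
h=\tfrac12\big(I_\theta^+[Z]-R(Z)\big)+(1-\theta)\eta . \label{Rules}
\end{equation}
In both cases $\int h=J[Z]/2$. By (\ref{Cost}), the outer function $f$ with modulus $e^{h-K(Z)/2}$ has $f(0)=e^{-K(Z_0)/2}$. Cauchy's formula gives
\begin{equation}
\psi_{Z_0}^{\otimes m}=\int f^m|Z\rangle^{\otimes m}=u_m+v_m ,
\end{equation}
where $v_m$ is the integral over $\Gamma$ and $u_m$ is the rest. Up to a phase, the integrand is $e^{mh}\psi_Z^{\otimes m}$. Hence $\|u_m\|\le e^{-m\theta\eta}\to0$.

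\medskip\noindent{\it The lower bound.}
Take the first rule in (\ref{Rules}) and write $I^-=I_\theta^-[Z]$. By (a), the squared overlap of $v_m$ with any unit product vector is at most $e^{-m(I^--2\eta)}$. Let $\omega_m$ be the partial trace of $|v_m\rangle\langle v_m|$ over party $k+1$. Maximizing over the factor of that party, and using convexity, we get $\Tr\omega_m\sigma\le e^{-m(I^--2\eta)}$ for all separable $\sigma$. Let $T_m$ be the spectral projector of $\omega_m$ onto the eigenvalues at least $e^{-m(S+2\eta)}$. Then
\begin{equation}
\Tr T_m\sigma\le e^{-m(I^--S-4\eta)}\qquad\hbox{for all separable }\sigma . \label{Test}
\end{equation}

The purifying party has entropy $S$. It therefore has a typical projector $\Pi_m$ of rank at most $e^{m(S+\eta)}$ with $\|(1-\Pi_m)\psi_{Z_0}^{\otimes m}\|\to0$. Summing over an orthonormal basis of its range gives
\[
\|((1-T_m)\otimes\Pi_m)v_m\|^2\le e^{m(S+\eta)}\,\|(1-T_m)\omega_m\|\le e^{-m\eta}.
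\]
Together with $u_m\to0$, this shows that $\Tr T_m\rho^{\otimes m}\to1$. Data processing under the test $T_m$ gives $D(\rho^{\otimes m}\|\sigma)\ge-\Tr(T_m\rho^{\otimes m})\log\Tr(T_m\sigma)-\log2$. We insert (\ref{Test}), divide by $m$, and let $m\to\infty$ and then $\eta\to0$. This proves the first inequality in (\ref{Sandwich}).

\medskip\noindent{\it The upper bound.}
Take the second rule in (\ref{Rules}) and write $I^+=I_\theta^+[Z]$. By continuity there is a piecewise constant choice of $W\in\cP$ along $\Gamma$ with $s(Z,W)\le R(Z)+2\eta$. Applying (b) to each copy, we obtain
\[
v_m=\int\phi\otimes\chi\;d\nu ,
\]
where $\phi$ is a unit product vector of the first $k$ parties, $\chi$ is a unit vector of party $k+1$, and $\nu$ is a positive measure of mass $\Lambda\le e^{m(I^+/2+2\eta)}$.

The photon number distribution of a Gaussian state decays exponentially. So $c_\tau=\Tr\rho\tau^{-1}$ is finite for a sufficiently hot product thermal state $\tau$. Consider the separable state
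\begin{equation}
\sigma_m=\frac1{2\Lambda}\int|\phi\rangle\langle\phi|\,d\nu+\frac12\tau^{\otimes m}.
\end{equation}
Put $t_m=m(I^++5\eta)$, and let $F_m$ be the spectral projector of $-\log\sigma_m$ onto $(t_m,\infty)$. For a unit vector $y$ in the range of $F_m\otimes1$, the Cauchy--Schwarz inequality gives
\[
|\langle y|v_m\rangle|^2\le2\Lambda^2\langle y|\sigma_m\otimes1|y\rangle\le2\Lambda^2e^{-t_m}\le2e^{-m\eta}.
\]
Hence $p_m=\Tr F_m\rho^{\otimes m}\to0$.

Operator monotonicity gives $\Tr\rho^{\otimes m}\sigma_m^{-1}\le2c_\tau^m$. In the state $\rho^{\otimes m}$, the probability that $-\log\sigma_m$ exceeds $t\ge t_m$ is thus at most $\min\{p_m,2c_\tau^me^{-t}\}$. Integration over $t$ yields
\[
D(\rho^{\otimes m}\|\sigma_m)+mS\le t_m+m\,p_m\log c_\tau+2 .
\]
The same limits as before prove the second inequality in (\ref{Sandwich}).

\medskip\noindent{\it An extremal disc.}
It remains to close the gap in (\ref{Sandwich}). We will find a disc that is nearly optimal for $I^-_\theta$, and its stationarity condition will produce a matching disc for $I^+_\theta$.

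Fix $0<\epsilon<1$ and $0<\theta\le(1-\|Z_0\|)/4$. Let $w=1-\epsilon$ on $\Gamma$ and $w=0$ elsewhere. Extend $K$ and $K_1=K-G$ to the closure of $\cD$ by the formulas
\[
K=\sup_{W\in\cD}h_W,\qquad K_1=\sup_{W\in\cP}h_W .
\]
Both are nonnegative, since $h_0=0$. Taking $W=tZ$ with $t\uparrow1$ shows that $K(Z)=\infty$ when $\|Z\|=1$. Over all holomorphic maps from the unit disc to the closure of $\cD$, with free center, we minimize
\begin{equation}
{\cal F}[Z]=\int\big[(1-w)K(Z)+wK_1(Z)\big]+\log|\det(1-\bar Z_0Z(0))| . \label{Fun}
\end{equation}

These maps form a compact set under locally uniform convergence, and the last term of (\ref{Fun}) is continuous. For fixed $W$, the functions $h_W\circ Z$ are harmonic and uniformly bounded. Along a convergent sequence their boundary values therefore converge weak-$*$, so $Z\mapsto\int_Eh_W(Z)$ is continuous for every measurable set $E$. By monotone convergence, the integral of $K(Z)$ or $K_1(Z)$ over an arc is the supremum of the sums $\sum_a\int_{E_a}h_{W_a}(Z)$ over finite measurable partitions of the arc and choices of $W_a$. Thus ${\cal F}$ is lower semicontinuous and has a minimizer $Z$. Since ${\cal F}[Z]\le{\cal F}[0]=0$ and $1-w\ge\epsilon$, this minimizer is a disc.

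By (a), the maximizer $W(Z)$ in the definition of $K_1$ is unique. By the envelope theorem, $K_1$ is continuously differentiable on $\cD$ and has the derivative of $h_{W(Z)}$. On the circle define
\begin{equation}
P=(1-w)P(Z,Z)+wP(Z,W(Z)),\qquad Q=1+PZ,\qquad q=\tr Q,\qquad\delta=1-\|Z\| .
\end{equation}
By (\ref{Half}), the Hermitian part of $Q$ is at least $\frac12$, and
\begin{equation}
\re q\ge\epsilon\tr(1-\bar ZZ)^{-1}\ge\frac{\epsilon}{2\delta}. \label{qLow}
\end{equation}

We first vary $Z$ to $(1-t)Z$, with $0<t\le\frac12$. By (\ref{Half}), the difference quotients of the integrand in (\ref{Fun}) are at most $n$. They tend to $n-\re q$ as $t\to0$. Minimality and Fatou's lemma give $\int\re q<\infty$, so $1/\delta$ is integrable. The outer function $f$ with modulus $\delta$ therefore exists, and $1/f\in H^1$.

We next vary $Z$ to $Z+tfY$, where $Y$ is a symmetric matrix polynomial. For small real $t$ of either sign, the boundary norm is at most $1-\delta/2$. The variation is thus allowed, and the derivative of the integrand is uniformly bounded. Using both $Y$ and $iY$, we find
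\begin{equation}
\int f\tr(PY)=f(0)\tr\big[P(Z(0),Z_0)\,Y(0)\big]. \label{EL}
\end{equation}
Taking monomials for $Y$ shows that the bounded function $fP$ has no negative Fourier coefficients and has mean $f(0)P(Z(0),Z_0)$. We multiply by $1/f$ and conclude that $P$ extends to the unit disc with entries in $H^1$, and that $P(0)=P(Z(0),Z_0)$.

\medskip\noindent{\it The dual disc.}
Now $Q=1+PZ$ also has entries in $H^1$. Its Hermitian part is then at least $\frac12$ throughout the unit disc, so $Q^{-1}$ is bounded and holomorphic. Set $C=Q^{-1}P$, which has entries in $H^1$. By (\ref{Half}) we have $[1+P(Z,X)Z]^{-1}P(Z,X)=\bar X$ for every $X\in\cD$. It follows that $C(0)=\bar Z_0$ and that $C=\bar X$ on the circle. Here $X=Z$ outside $\Gamma$, and on $\Gamma$ the matrix $X$ is given by (c) with $W=W(Z)$. In particular $\|C\|<1$ almost everywhere on the circle, and hence everywhere inside.

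On the circle $Q=(1-\bar XZ)^{-1}$. From (\ref{dDef}) and (\ref{Gap}) we get, almost everywhere,
\begin{equation}
K(Z)+K(X)-\log|\det Q|+1_\Gamma R(X)\le1_\Gamma\big(G(Z)+n\epsilon\big). \label{Point}
\end{equation}
Since $\det Q^{-1}$ is bounded and holomorphic, $\log|\det Q|$ is integrable, and
\[
\int\log|\det Q|\le\log|\det Q(0)|=K(Z(0))+K(Z_0)-d(Z(0),Z_0)\le K(Z(0))+K(Z_0).
\]
By (\ref{Point}), $K(X)$ is integrable. Therefore $Z^+(\zeta)=\overline{C(\bar\zeta)}$ is a disc centered at $Z_0$. Integrating (\ref{Point}), and using the symmetry of $\Gamma$ under $\zeta\mapsto\bar\zeta$, we obtain
\begin{equation}
I_\theta^+[Z^+]\le I_\theta^-[Z]+n\epsilon . \label{Dual}
\end{equation}

\medskip\noindent{\it Restoring the center.}
The center of $Z$ need not be $Z_0$, but it is close to it:
\begin{equation}
\|Z(0)-Z_0\|=\Big\|\int_\Gamma(Z-X)\Big\|\le2\theta . \label{Center}
\end{equation}
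To move the center, we need to bound the squeezing of $Z$ along $\Gamma$. For $\pi\theta<\varphi<2\pi\theta$ consider
\[
f_\varphi(\zeta)=\frac{1+\zeta}{\sqrt{(1-e^{i\varphi}\zeta)(1-e^{-i\varphi}\zeta)}},\qquad
f_\varphi(0)=1,\qquad
f_\varphi(e^{it})^2=\frac{\cos^2(t/2)}{\sin^2(\varphi/2)-\sin^2(t/2)} .
\]
This $H^1$ function is imaginary for $\varphi<|t|\le\pi$. For $|t|<\varphi$ it is real and at least $1/\sin(\varphi/2)\ge1/(\pi\theta)$. Its singularities are inverse square roots, so by Fubini's theorem $qf_\varphi$ is integrable for almost every $\varphi$. For such $\varphi$, the product $qf_\varphi\in H^{1/2}$ lies in $H^1$. Since $\re q>0$, and $q$ is real outside $\Gamma$,
\[
\frac1{\pi\theta}\int_\Gamma\re q\le\int\re(qf_\varphi)=\re q(0)\le\frac n{1-\|Z_0\|}.
\]
We have $\|2V_Z\|=(1+\|Z\|)/(1-\|Z\|)\le2/\delta$, so (\ref{qLow}) gives
\begin{equation}
\int_\Gamma\|2V_Z\|\le c_1\theta/\epsilon . \label{Energy}
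\end{equation}
Here and below, the constants $c_i$ depend only on $n$ and $\|Z_0\|$.

The matrix ${\bf M}'=(2V_{Z_0})^{1/2}(2V_{Z(0)})^{-1/2}$ is symplectic and maps $Z(0)$ to $Z_0$. By (\ref{Center}) and smoothness, $\|{\bf M}'^{-1}-1\|\le c_2\theta$. Let $Z^-$ be the image of the disc $Z$ under ${\bf M}'$. It is a disc centered at $Z_0$, and $J[Z^-]=J[Z]$ by the invariance of $d$. At almost every boundary point,
\[
\|V_Z^{-1/2}{\bf M}'^{-1}V_Z^{1/2}\|\le1+c_2\theta\|2V_Z\|=:\ell,\qquad\hbox{so}\qquad V_Z\le\ell^2V_{Z^-} .
\]
The covariance form of $d$ in (\ref{dDef}) then gives $G(Z)\le G(Z^-)+2n\log\ell$. With (\ref{Energy}), this implies $I_\theta^-[Z]\le I_\theta^-[Z^-]+c_3\theta/\epsilon$. We insert this into (\ref{Dual}) and choose $\epsilon=\sqrt\theta$. The two discs $Z^\pm$, both centered at $Z_0$, then satisfy
\begin{equation}
I_\theta^+[Z^+]-I_\theta^-[Z^-]\le(n+c_3)\sqrt\theta . \label{Rate}
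\end{equation}

Equations (\ref{Sandwich}) and (\ref{Rate}) together prove our main result.

\medskip\noindent
{\bf Theorem.} {\it Let $\rho$ be a Gaussian state of finitely many modes and any number of parties. Let $\frac12{\bf M}{\bf M}^T$ be the covariance matrix of a Gaussian purification, and let $Z_0$ be given by (\ref{Z0}). Then
\begin{equation}
\boxed{\;E_R^\infty(\rho)+S(\rho)=\sup_{\theta,Z}\frac1\theta\left[\int_\Gamma G(Z)-\int d(Z,Z_0)\right]
=\inf_{\theta,Z}\frac1\theta\left[\int_\Gamma R(Z)+\int d(Z,Z_0)\right]\;} \label{Main}
\end{equation}
where $0<\theta<1$, and $Z$ runs over the symmetric $n\times n$ matrix polynomials with $Z(0)=Z_0$ and $\|Z(\zeta)\|<1$ for $|\zeta|\le1$. If $\theta\le(1-\|Z_0\|)/4$ is held fixed, each of the two optimizations is within $c\sqrt\theta$ of the left-hand side, where $c$ depends only on $n$ and $\|Z_0\|$.}

\section{Discussion}\label{Discussion}

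Formula (\ref{Main}) involves only covariance matrices of $n$ modes. It contains no limit over copies and no non-Gaussian state. We now list its consequences.

(1) The constant disc gives $G(Z_0)\le E_R^\infty(\rho)+S(\rho)\le R(Z_0)$. For pure $\rho$, both ends vanish exactly when ${\bf M}{\bf M}^T$ has no blocks between different parties. With one mode per party, this is the separability condition of \cite{source}. That condition is thus the case of (\ref{Main}) in which the state is pure and the value is zero.

(2) The measure is additive on Gaussian states:
\begin{equation}
E_R^\infty(\rho\otimes\rho')=E_R^\infty(\rho)+E_R^\infty(\rho').
\end{equation}
The inequality $\le$ follows from the definition. For the converse, (a) gives $I_\theta^-[Z\oplus Z']=I_\theta^-[Z]+I_\theta^-[Z']$. By the theorem, both terms are nearly optimal for suitable discs and a common small $\theta$.

(3) The right-hand sides of (\ref{Main}) do not single out the purifying party. Hence a pure Gaussian state $\psi$ of three or more parties satisfies
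\begin{equation}
E_R^\infty(\psi)=E_R^\infty(\Tr_i\psi)+S(\Tr_i\psi)\qquad\hbox{for every party }i .
\end{equation}
For three parties, Plenio and Vedral \cite{pv} proved the inequality $\ge$ and obtained equality under an assumption of reversibility. A relation of similar form has been proposed for holographic states \cite{mori}.

(4) The value $E=E_R^\infty(\rho)$ is the exact rate of entanglement testing, with a strong converse. This is the statement of \cite{stein}, here in infinite dimension. Every rate below $E$ is achieved by the tests (\ref{Test}). Conversely, suppose that $0\le T\le1$ and $\Tr T\sigma\le e^{-mE'}$ for all separable $\sigma$, with $E'>E$. In the proof of the upper bound, choose the disc and $\eta$ so that $I^+-S+6\eta<E'$. Let $\Pi$ be the spectral projector of $\rho^{\otimes m}$ onto the eigenvalues at most $e^{-m(S-\eta)}$. Since $1-F_m\le e^{t_m}\sigma_m$, the Hilbert--Schmidt norm obeys
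\[
\big\|T^{1/2}(1-F_m)(\rho^{\otimes m})^{1/2}\Pi\big\|_2^2\le e^{-m(S-\eta)+t_m}\Tr T\sigma_m\to0 .
\]
As $\Tr F_m\rho^{\otimes m}\to0$ and $\Tr\Pi\rho^{\otimes m}\to1$, it follows that $\Tr T\rho^{\otimes m}\to0$.

(5) If the entries of ${\bf M}$ are computable numbers, then so is $E_R^\infty(\rho)$. Enumerate the rational values of $\theta$ and the polynomials $Z_0+\sum_{l\ge1}Y_l\zeta^l$ with symmetric complex rational coefficients. The strict condition $\max_{|\zeta|=1}\|Z\|<1$ can be verified in finite time whenever it holds. The values $I_\theta^\pm[Z]$ are then computable, because $G$ and $R$ are minima of explicit functions over explicit compact sets. By (\ref{Main}) and continuity, the resulting lower and upper bounds eventually differ by less than any given tolerance.

(6) A simple family of discs gives closed expressions. Let $g(x)=(x+1)\log(x+1)-x\log x$. After any local symplectic transformation, let $e^{\pm2r_j}$ be the eigenvalues of ${\bf M}{\bf M}^T$. Then
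\begin{equation}
E_R^\infty(\rho)\le\frac12\sum_{j=1}^ng(\sinh^2r_j)-S(\rho), \label{Closed}
\end{equation}
{\it with equality if the diagonal blocks of $Z_0(\bar Z_0Z_0)^l$ vanish for $0\le l<n$.}

To prove this, write $Z_0=U\diag(\lambda_j)U^T$ with $\lambda_j=\tanh r_j$, and take $Z(\zeta)=U\diag(\lambda_j^{b(\zeta)})U^T$, with $0^b=0$. Here $b$ is the holomorphic function with $b(0)=1$ whose real part is bounded, equals a constant $u>0$ on $\Gamma$, and equals $(1-\theta u)/(1-\theta)$ outside $\Gamma$. Put $\kappa(u)=-\frac12\sum_j\log(1-\lambda_j^{2u})$. Then
\[
\lim_{\theta\to0}\frac{J[Z]}\theta=\kappa(u)-\kappa(1)+(1-u)\kappa'(1),\qquad
\kappa(1)-\kappa'(1)=\frac12\sum_jg(\sinh^2r_j).
\]
For $u=2$ we have $R(Z)\le s(Z,0)=2\kappa(1)-\kappa(2)$ on $\Gamma$, and (\ref{Closed}) follows from (\ref{Sandwich}). For the equality, note that each $Z(\zeta)$ is a linear combination of the matrices $Z_0(\bar Z_0Z_0)^l$ with $l<n$. If their diagonal blocks vanish, (a) gives $G(Z)=K(Z)=\kappa(u)$ on $\Gamma$. Then $I_\theta^-[Z]\to\kappa(1)-(1-u)\kappa'(1)$, and we let $u\to0$.

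As an example, let $N$ be a symmetric conference matrix of order six. It has zero diagonal, entries $\pm1$ elsewhere, and $N^2=5$. Give one mode to each of six parties and take $Z_0=N\tanh r/\sqrt5$. This pure state has $E_R^\infty=3g(\sinh^2r)$. Each mode is thermal with entropy $g(\sinh^2r)$, so the mixed state of any five parties has $E_R^\infty=2g(\sinh^2r)$.

(7) A single Gaussian reference state cannot replace the discs. The inequality $E_R<E_R^G$ was known in examples \cite{mw}. In fact,
\begin{equation}
E_R^\infty(\rho)\le E_R(\rho)<E_R^G(\rho)\qquad\hbox{\it for every entangled Gaussian state }\rho . \label{Never}
\end{equation}
The infimum defining $E_R^G$ is attained: data processing under homodyne detection bounds the first and second moments on its sublevel sets, and $D$ is lower semicontinuous. So it suffices to show that a separable Gaussian state $\sigma$ with $D(\rho\|\sigma)=E_R(\rho)$ must equal $\rho$.

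By the Werner--Wolf criterion \cite{ww,hyllus}, $V_\sigma=\gamma+N$, where $\gamma$ is the covariance of a pure product Gaussian state and $N\ge0$. Optimality under displacements of $\sigma$ makes its first moments zero. Work in the Williamson frame of $\sigma$. Any vacuum factor of $\sigma$ is also a factor of $\rho$, since $D(\rho\|\sigma)<\infty$. On such a factor, the uncertainty relation forces $\gamma=\frac12{\bf 1}$, so the corresponding rows and columns of $N$ vanish. The variations below leave these factors fixed. We may therefore omit them and take $\sigma$ to be a faithful product of thermal states. Put $\Delta=V_\rho-V_\sigma$.

We first show that $\Delta\le0$. Let $\hat\xi$ be the vector of quadratures. Commuting a displacement operator through $\sigma^{1/2}$ shows that, for every real vector $y$,
\[
\sigma_y=\sigma^{1/2}\exp\big(y\cdot\hat\xi-\tfrac12y^TV_\sigma y\big)\,\sigma^{1/2}
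\]
is a displaced copy of $\sigma$. It is thus separable. Comparison with $(\sigma+u\sigma_y)/(1+u)$ gives $\Tr\rho[\log(\sigma+u\sigma_y)-\log\sigma]\le u$ for $u>0$. Write the left side as an integral of nonnegative resolvent differences, divide by $u$, and apply Fatou's lemma as $u\to0$. The result is
\begin{equation}
1\ge\int_0^\infty\Tr\big[\rho(\sigma+\lambda)^{-1}\sigma_y(\sigma+\lambda)^{-1}\big]d\lambda
=\int_{\mathbb R}\beta_0(t)\exp\big(\tfrac12y_t^T\Delta y_t\big)dt . \label{Mod}
\end{equation}
Here $\beta_0(t)=\pi/[4\cosh^2(\pi t/2)]$, and $y_t$ is the rotation of $y$ defined by $y_t\cdot\hat\xi=\sigma^{it/2}(y\cdot\hat\xi)\sigma^{-it/2}$. The equality follows from the scalar identity \cite{sbt}
\[
\int_0^\infty\frac{\sqrt{ab}\;d\lambda}{(a+\lambda)(b+\lambda)}=\int_{\mathbb R}\beta_0(t)(a/b)^{it/2}dt ,
\]
applied in the Fock basis. (Optimality conditions of this kind are used in \cite{brt} to study additivity.) The sums converge absolutely, since the entries of $\rho$ decay exponentially in the photon numbers and those of $e^{y\cdot\hat\xi}$ grow subexponentially. If $y^T\Delta y>0$ for some $y$, then large multiples of $y$ violate (\ref{Mod}). Hence $\Delta\le0$.

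Next, the Gaussian states with covariance $V_\sigma+uN$ are separable for $|u|\le1$. The derivative of the relative entropy along this family must therefore vanish at $u=0$. We have $-\log\sigma=\frac12\hat\xi^TH\hat\xi+{\rm const}$, where
\[
H=\frac12\int_{-1}^1L_t^{-1}dt,\qquad L_t=V_\sigma+\frac{it}2\Omega>0 .
\]
This formula is due to Miller; see Sec.~3.1 of \cite{mw}. The derivative in question is
\[
\frac12\tr\Big(\Delta\frac{dH}{du}\Big)=-\frac14\int_{-1}^1\tr\big(\Delta L_t^{-1}NL_t^{-1}\big)dt .
\]
The integrand is continuous and has a fixed sign, so it vanishes identically. Thus $\Delta L_1^{-1}N=0$. For $v$ in the kernel of $\gamma+\frac i2\Omega$ we have $Nv=L_1v$, and therefore $\Delta v=0$. Since $\gamma$ is pure, this kernel and its complex conjugate span the whole space. As $\Delta$ is real, $\Delta=0$ and $\rho=\sigma$. This proves (\ref{Never}).

\medskip
We close with two comments on what remains open.

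(i) Formula (\ref{Main}) is variational. We have bounded the error in $\theta$, but not the degree of the polynomials needed to reach a given accuracy. Point (5) therefore carries no bound on the running time.

(ii) The theorem determines the regularized measure. For the single-copy measure $E_R$, point (7) excludes Gaussian optimizers, but it does not identify the closest separable state.

\end{document}
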